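\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Fq}{\FF_q}
\newcommand{\Fb}{\overline{\FF}_q}
\newcommand{\kb}{\overline{k}}
\newcommand{\T}{\theta}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
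\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Leg}{Leg}

\title[Gamma Values and Periods at Several Places]{On Special Gamma Values and Periods at Several Places: A Lindemann-Weierstrass Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A period of a $t$-motive, $\infty$-adic or $v$-adic, can be evaluated at algebraic points in place of $\T$. This puts the periods of all places into one field. We prove that the values of transcendental periods of mixed $t$-motives at $r$ algebraic points are algebraically independent, unless two of the points lie, up to Frobenius, on one of finitely many explicit plane curves over $\Fq$. For the special arithmetic gamma values, we determine all algebraic relations, at all places and all algebraic points simultaneously. For multiple zeta values, we give a necessary and sufficient condition for independence.
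\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Euler's gamma values and Morita's $p$-adic gamma values lie in unrelated topological fields, so one cannot ask for a polynomial relation between them. One compares their relations instead. Over function fields, the relations among Goss' special arithmetic gamma values were determined by Chang-Papanikolas-Thakur-Yu \cite{CPTY10} at the infinite place, and by Chang-Wei-Yu \cite{CWY24} at a finite place $v$ (see also the work of Adam discussed in \cite[\S1.4]{CWY24}). From these results, T.-W. Chang \cite{Cha26} obtained an isomorphism, given by Thakur's Gauss sums, between the algebras of normalized $\infty$-adic and $v$-adic gamma values.

In positive characteristic a direct comparison is also possible. Every completion of $\Fq(\T)$ is a field of Laurent series. Expanding the $\infty$-adic gamma values in $1/\T$ and the $v$-adic ones in $v$, we get two families of series in one variable. Are they algebraically related? The same question arises for every algebraic identification of the completions, and for zeta values, logarithms and all other periods. In other words, a period is a function of $\T$, and we may ask for the relations among its values at different algebraic points. The classical model is the Lindemann-Weierstrass theorem. A recent one is the theorem of Adamczewski-Faverjon \cite{AF20} on Mahler functions at multiplicatively independent points.

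Papanikolas' theorem \cite{Pap08} describes the relations among the $\infty$-adic periods for one fixed $\T$. Denis \cite{Den98} and Chang-Papanikolas-Yu \cite{CPY11} kept $\T$ fixed and varied the constant field, for Carlitz periods and Carlitz zeta values respectively. Chang-Wei-Yu \cite{CWY24} changed the variable in order to treat $v$ as an infinite place, one place at a time. In the present paper, we let the variable and the place vary together, for arbitrary mixed $t$-motives.

\subsection{The main results}

Let $q$ be a power of a prime $p$, and put $A:=\Fq[\T]$ and $k:=\Fq(\T)$. For a place $v$ of $k$, finite or infinite, let $k_v$ be the completion and $\CC_v$ its completed algebraic closure. Let $\kb$ be the algebraic closure of $k$ in $\CC_\infty$. Each $\alpha\in\kb\setminus\Fb$ gives an embedding $k\to\CC_\infty$, $\T\mapsto\alpha$, and hence a place $v(\alpha)$ of $k$. Every place arises in this way. For $f\in\CC_{v(\alpha)}$, we write $f^{[\alpha]}\in\CC_\infty$ for the result of substituting $\alpha$ for $\T$ (see \S\ref{sss-subst}).

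By a \textit{period} we mean a period of a mixed $t$-motive at some place (Definition \ref{def-period}). Examples are the periods, quasi-periods and logarithms of Drinfeld modules, multiple zeta values, special arithmetic gamma values at all places, and the $v$-adic periods at places of good reduction.

\begin{thm}[see Theorem \ref{thm-main} and Corollary \ref{cor-finite}]
Let $f_1,\dots,f_r$ be transcendental periods at places $v_1,\dots,v_r$. There is an explicit finite set $\Sigma$ of non-zero polynomials in $\Fq[X,Y]$ with the following property. For all $\alpha_1,\dots,\alpha_r\in\kb\setminus\Fb$ with $v(\alpha_i)=v_i$, the values
$$
f_1^{[\alpha_1]},\dots,f_r^{[\alpha_r]}
$$
are algebraically independent over $\kb$, unless $P(\alpha_i^{p^a},\alpha_j^{p^b})=0$ for some $i\neq j$, $P\in\Sigma$ and $a,b\in\ZZ$.
\end{thm}

For instance, if $f$ is a transcendental $\infty$-adic period, then $f$ and $f^{[\alpha]}$ are algebraically independent for all $\alpha$ with $|\alpha|>1$ outside finitely many Frobenius orbits. We also deduce an analog of H\"older's theorem (Corollary \ref{cor-holder}).

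For the arithmetic gamma values the answer is complete. Let $\Gc(\alpha)\subseteq\CC_\infty$ be the field generated over $\kb$ by the special $v(\alpha)$-adic arithmetic gamma values, evaluated at $\alpha$.

\begin{thm}[see Theorem \ref{thm-gamma} and Corollary \ref{cor-mobius}]
All algebraic relations among the special arithmetic gamma values, taken at all places and all algebraic points, come from explicit monomial relations. The fields $\Gc(\alpha)$ and $\Gc(\beta)$ are algebraically independent over $\kb$ if and only if $\beta^{p^a}\notin\PGL_2(\Fb)\cdot\alpha$ for all $a\in\ZZ$.
\end{thm}

Taking $\alpha=\T$ and for $\beta$ a root of $v(X)=1/\T$ answers the question above. The two families of series are algebraically independent of each other exactly when $\deg v\geq2$.

Theorem \ref{thm-mzv} gives an exact criterion for Thakur's multiple zeta values. It implies, for example, that the fields generated by the multiple zeta values of the rings $\Fq[\T^n]$, $p\nmid n$, are algebraically independent.

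\begin{rem}
Our only transcendence input is the Anderson-Brownawell-Papanikolas criterion \cite{ABP04}, as refined by C.-Y. Chang \cite{Cha09}. We apply it after a restriction of scalars, as in \cite{CWY24}. The main point is to compare difference Galois groups which we cannot compute. We show that every non-trivial object generated by a mixed $t$-motive has singularities that cannot be removed, and that these fill at least a fixed proportion of a fiber, over any extension of the coefficient field (Propositions \ref{prop-nolegs} and \ref{prop-density}).
\end{rem}

\begin{rem}
For a general mixed $t$-motive our criterion is sufficient but not necessary. We do not treat non-mixed $t$-motives or transcendental $\alpha$.
\end{rem}

\subsection{Outline of the paper}

In \S\ref{ss-subst} and \S\ref{ss-periods}, we define the substitutions and the periods. The results are stated in \S\ref{ss-results}, where we also compare them with the isomorphism of \cite{Cha26}.

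The proofs occupy \S\ref{sec-proof}. We place all the difference equations on one curve (\S\ref{ss-prelim}) and pass from values to functions (\S\ref{ss-values}). In \S\ref{ss-legs} we study their singularities, and in \S\ref{ss-proof-main} we prove the independence theorem. Gamma values and multiple zeta values are treated in \S\ref{ss-gamma} and \S\ref{ss-mzv}.

\section{Periods as functions of \texorpdfstring{$\T$}{theta}}

\subsection{Substitutions and gamma values}\label{ss-subst}

\subsubsection{Substitutions}\label{sss-subst}

Let $\alpha\in\kb\setminus\Fb$ and $v=v(\alpha)$. Thus $v=\infty$ if $|\alpha|>1$. Otherwise $v$ is the minimal polynomial over $\Fq$ of the unique $\varepsilon\in\Fb$ with $|\alpha-\varepsilon|<1$. The embedding $\T\mapsto\alpha$ extends uniquely to a continuous embedding $k_v\to\CC_\infty$. It extends further to a continuous isomorphism
$$
\CC_v\longrightarrow\CC_\infty,\qquad f\longmapsto f^{[\alpha]}.
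$$
Our results hold for every choice of the last extension. It maps the algebraic closure of $k$ in $\CC_v$, which we also denote by $\kb$, onto $\kb$. Conversely, every continuous $\Fq$-linear field isomorphism $\CC_v\to\CC_\infty$ with this property has this form.

We put
$$
H:=\Aut(\kb/\Fq),\qquad H(\alpha):=\Aut(\kb/\Fq(\alpha)),\qquad
s(\alpha,\beta):=[\Fq(\alpha,\beta):\Fq(\alpha)]_{\mathrm{sep}}.
$$
Let $\Fr\in H$ be the $q$-th power map. Extensions of $\kb$ in $\CC_\infty$ are called \textit{algebraically independent} if their transcendence bases together form an algebraically independent family over $\kb$.

\subsubsection{Arithmetic gamma functions}

Let $D_0:=1$ and $D_n:=(\T^{q^n}-\T)D_{n-1}^q$, and put $\overline{D}_n:=D_n\T^{-\deg D_n}$. For a monic irreducible $v$ of degree $d$, put $\tilde D_n:=D_n$ if $n<d$, and $\tilde D_n:=D_n/(v^{q^{n-d}}D_{n-d})$ otherwise. For $y=\sum y_nq^n\in\ZZ_p$ with $0\leq y_n<q$, Goss \cite[Appendix]{Gos80} defined
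$$
\Pi_\infty(y):=\prod_{n\geq0}\overline{D}_n^{\,y_n}\in k_\infty^\times
\qquad\text{and}\qquad
\Pi_v(y):=\prod_{n\geq0}(-\tilde D_n)^{y_n}\in k_v^\times .
$$
All these functions are contained in the single function
$$
\Pi(y;\alpha):=\Pi_{v(\alpha)}(y)^{[\alpha]}\in\CC_\infty^\times .
$$
The field $\Gc(\alpha)$ is generated over $\kb$ by the $\Pi(y;\alpha)$ with $y\in\QQ\cap\ZZ_p$.

\subsection{Periods of mixed \texorpdfstring{$t$}{t}-motives}\label{ss-periods}

\subsubsection{Mixed $t$-motives}

For a function $f$ of $t$, let $f^{(n)}$ be obtained by raising its coefficients to the power $q^n$. A \textit{$t$-motive} $M$ of rank $m$ is given by a matrix
$$
\Phi\in\GL_m\bigl(\kb[t,(t-\T)^{-1}]\bigr).
$$
It is the space of row vectors $\kb(t)^m$ with the operator $\sigma_q(a):=a^{(-1)}\Phi$. A subquotient of $M$ is \textit{pure} if it contains a lattice $\Lf$ over the local ring of $t=\infty$ such that $\sigma_q^e\Lf=t^a\Lf$ for some $e\in\NN$ and $a\in\ZZ$. We call $M$ \textit{mixed} if it has a finite filtration with pure quotients. No condition is placed on the order of their weights.

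\begin{defn}\label{def-period}
A \textit{trivialization of $M$ at $v$} is an invertible matrix $\Psi$ such that
\begin{equation}\label{eq-triv}
\Psi^{(-1)}=\Phi\,\Psi\,\Phi_0^{-1}\qquad\text{for some }\Phi_0\in\GL_m(\Fb(t)),
\end{equation}
whose entries are quotients of rigid analytic functions on $U_{\CC_v}$, for some dense open $U\subseteq\mathbb{A}^1_{\Fq}$. It is regular at $t=\T$ (Proposition \ref{prop-values}), and $\kb(\Psi(\T))$ is its \textit{period field}. A \textit{period at $v$} is an element of $\CC_v$ which is algebraic over such a field, with $M$ mixed.
\end{defn}

\subsubsection{The $\infty$-adic case}

A rigid analytic trivialization in the sense of \cite{Pap08} satisfies \eqref{eq-triv} with $\Phi_0=1$, and its entries are quotients of entire functions by \cite[Proposition 3.1.3]{ABP04}. For the period interpretations of Drinfeld logarithms, arithmetic gamma values and multiple zeta values, see \cite{CP12}, \cite{CPTY10} and \cite{AT09}.

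\subsubsection{The $v$-adic case}

Let $v$ be finite. Suppose that $M$ has good reduction, in the sense that the entries of $\Phi^{\pm1}$ are polynomials in $t$ and $(t-\T)^{-1}$ with $v$-integral coefficients. Let $\Phi_0\in\GL_m(\Fb(t))$ be the reduction of $\Phi$. Then
$$
\Psi:=\lim_{n\to\infty}\Phi^{(1)}\cdots\Phi^{(n)}\bigl(\Phi_0^{(1)}\cdots\Phi_0^{(n)}\bigr)^{-1}
$$
is a trivialization at $v$, with $U=\{v(t)\neq0\}$. To see this, multiply $\Phi$ by a power of $t-\T$ to make it polynomial. On any affinoid in $U_{\CC_v}$, consecutive terms then differ by $O(c^n\eta^{q^n})$ with $c>0$ and $\eta<1$, and the determinant is a convergent product. This is the usual limit formula behind the crystalline-de Rham comparison (cf. \cite{HK20}, \cite{CWY24}, \cite{Mat26}). By \cite{CWY24}, the special values of $\Pi_v$ are periods at $v$.

\subsection{The main results}\label{ss-results}

\begin{thm}\label{thm-main}
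Let $\alpha_1,\dots,\alpha_r\in\kb\setminus\Fb$. For each $i$, let $\Pc_i$ be a period field at $v(\alpha_i)$ of a mixed $t$-motive, and put $n_i:=\trdeg_{\kb}\Pc_i$. Suppose that
$$
\sum_{j<i}\frac{n_i}{s(\alpha_i,\alpha_j)}<1\qquad\text{for all }i.
$$
Then the fields $\Pc_1^{[\alpha_1]},\dots,\Pc_r^{[\alpha_r]}$ are algebraically independent over $\kb$.
\end{thm}

\begin{cor}\label{cor-finite}
Let $\alpha_i$ and $\Pc_i$ be as in the first two sentences of Theorem \ref{thm-main}, and put $n:=\max n_i$. If the fields $\Pc_i^{[\alpha_i]}$ are not algebraically independent, then
$$
P\bigl(\alpha_i^{p^a},\alpha_j^{p^b}\bigr)=0
$$
for some $i\neq j$, some $a,b\in\ZZ$, and some non-zero $P\in\Fq[X,Y]$ of degree at most $n(r-1)$ in each variable.
\end{cor}

Since $n_i$ is at most the square of the rank, the exceptional set is bounded in terms of $q$, $r$ and the ranks alone.

\begin{cor}\label{cor-holder}
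Let $f\in k_\infty$ be a transcendental period. Let $\rho\in\Fq(X)$ have a pole at $\infty$ and separable degree at least $2$. Then
$$
f,\quad f^{[\rho(\T)]},\quad f^{[\rho(\rho(\T))]},\quad\dots
$$
are algebraically independent over $\kb$.
\end{cor}

\subsubsection{Gamma values}

Fix $\ell\in\NN$. For $j\in\ZZ/\ell\ZZ$, let $\delta_j(\alpha):H\to\{0,1\}$ be the characteristic function of the set of $h\in H(\alpha)$ which act on $\FF_{q^\ell}$ as $\Fr^{-j}$. Let $V_\ell(\alpha)$ be the $\QQ$-vector space spanned by the functions
$$
\eta_j(\alpha):=
\begin{cases}
\delta_j(\alpha), & v(\alpha)=\infty,\\
\delta_j(\alpha)-\delta_{j-d}(\alpha), & v(\alpha)\text{ is finite of degree }d.
\end{cases}
$$

\begin{thm}\label{thm-gamma}
For all $\ell\in\NN$ and $\alpha_1,\dots,\alpha_r\in\kb\setminus\Fb$, we have
$$
\trdeg_{\kb}\kb\Bigl(\Pi(y;\alpha_i)\Bigm|1\leq i\leq r,\ y\in\frac{1}{q^\ell-1}\ZZ\Bigr)
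=\dim_\QQ\sum_{i=1}^rV_\ell(\alpha_i).
$$
Any of these values which are multiplicatively independent modulo $\kb^\times$ are algebraically independent over $\kb$.
\end{thm}

The monomial relations are described in Lemma \ref{lem-monomial} and \eqref{eq-gamma-omega}. For $r=1$ we recover the transcendence degrees $\ell$ and $\ell-\gcd(\ell,d)$ of \cite{CPTY10} and \cite{CWY24}.

\begin{cor}\label{cor-mobius}
Let $\alpha,\beta\in\kb\setminus\Fb$.
\begin{enumerate}
\item The fields $\Gc(\alpha)$ and $\Gc(\beta)$ are algebraically independent if and only if $\beta^{p^a}\notin\PGL_2(\Fb)\cdot\alpha$ for all $a\in\ZZ$.
\item Let $v$ be a finite place. There exists $\beta$ with $v(\beta)=v$ such that every element of $\Gc(\beta)$ is algebraic over $\Gc(\T)$ if and only if $\deg v=1$.
\end{enumerate}
\end{cor}

\subsubsection{A comparison with Chang's isomorphism}

By the main theorem of \cite{Cha26}, the algebra of normalized $v$-adic gamma values is isomorphic to a subalgebra of $\Gc(\T)$, for every finite $v$. Corollary \ref{cor-mobius}(2) shows that for $\deg v\geq2$ no change of variable accounts for this. No continuous $\Fq$-linear isomorphism $\CC_v\to\CC_\infty$ preserving $\kb$ carries the $v$-adic gamma values into the algebraic closure of $\Gc(\T)$.

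\begin{rem}
For $r=2$, the condition $s(\alpha_2,\alpha_1)>n_2$ in Theorem \ref{thm-main} is sharp for every value of $n_2$. Take the motive of the Carlitz $\FF_{q^\ell}[t]$-module. By \cite{CPTY10}, its period field has transcendence degree $\ell$, and the values $\Pi_\infty(y)$ with $(q^\ell-1)y\in\ZZ$ are algebraic over it. If $\FF_{q^\ell}=\Fq(\varepsilon)$ with $\varepsilon\neq0$, then $s(\varepsilon\T,\T)=\ell$ and $\delta_0(\varepsilon\T)=\delta_0(\T)$. So the two fields are dependent by Theorem \ref{thm-gamma}.
\end{rem}

\subsubsection{Multiple zeta values}

Thakur's multiple zeta values are the sums
$$
\zeta_A(s_1,\dots,s_e):=\sum a_1^{-s_1}\cdots a_e^{-s_e}\in k_\infty\qquad(s_i\in\NN)
$$
over monic $a_i\in A$ with $\deg a_1>\dots>\deg a_e$. For $|\alpha|>1$, their values at $\alpha$ are the multiple zeta values of the ring $\Fq[\alpha]$. Let $\Zc(\alpha)$ be the field that they generate over $\kb$.

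\begin{thm}\label{thm-mzv}
Let $\alpha_1,\dots,\alpha_r\in\kb$ with $|\alpha_i|>1$. The fields $\Zc(\alpha_1),\dots,\Zc(\alpha_r)$ are algebraically independent if and only if the characteristic functions of the subgroups $H(\alpha_1),\dots,H(\alpha_r)$ of $H$ are linearly independent over $\QQ$. This holds when the $\alpha_i$ are polynomials in $A$ of degrees prime to $p$ and the rings $\Fq[\alpha_i]$ are pairwise distinct.
\end{thm}

\begin{rem}
The condition on the degrees cannot be dropped. Let $q=p^2$. For an $\FF_p$-line $W\subseteq\Fq$, put $a_W:=\prod_{c\in W}(\T+c)$. Then $\sum_W\one_{H(a_W)}=\one_{H(\T^q-\T)}+p\cdot\one_{H(\T)}$. The corresponding $p+3$ fields are pairwise independent, but not independent.
\end{rem}

\section{Proof of the main results}\label{sec-proof}

\subsection{Preliminary lemmas}\label{ss-prelim}

\begin{lem}\label{lem-degree}
Let $\alpha,\beta\in\kb\setminus\Fb$ and $h\in H(\alpha)$. If $h(\beta)=\beta^{q^n}$ with $n\in\ZZ$, then $n=0$.
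\end{lem}

\begin{proof}
The ratio $[E:\Fq(\beta)]/[E:\Fq(\alpha)]$ does not depend on the global field $E$ containing $\alpha$ and $\beta$. It is unchanged when $h$ is applied to the pair $(\alpha,\beta)$. It is multiplied by $q^n$ when $\beta$ is replaced by $\beta^{q^n}$.
\end{proof}

\subsubsection{The curve}\label{sss-curve}

Let $F\subseteq\kb$ be a global field containing $\alpha_1,\dots,\alpha_r$. Let $\FF_Q$, with $Q=q^L$, be its field of constants, and let $C$ be its smooth projective curve over $\FF_Q$. Put
$$
\Kc:=\kb(C)=\Frac(F\otimes_{\FF_Q}\kb)\qquad\text{and}\qquad t_i:=\alpha_i\otimes1.
$$
We regard $F$ as the subfield $F\otimes1$ of $\Kc$. The points of $C(\Fb)$ are called \textit{constant}. The other points of $C(\kb)$ are called \textit{non-constant}, and they are the $\FF_Q$-embeddings $F\to\kb$. Let $\xi$ be the inclusion, so that $t_i(\xi)=\alpha_i$. Let $\varphi$ be the $Q$-th power Frobenius on points.

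Let $\mathfrak X$ be the set of $\varphi^{\ZZ}$-orbits of non-constant points. For $h\in H$, the $\FF_Q$-linear maps among the $\Fr^n\circ h|_F$, $n\in\ZZ$, form one orbit $[h]$, and every orbit has this form. Put
$$
X_i:=\{[h]\mid h\in H(\alpha_i)\}\subseteq\mathfrak X .
$$
This is the finite set of orbits which meet one of the fibers $t_i=\alpha_i^{q^n}$, $n\in\ZZ$. Each point of such a fiber has multiplicity $e_i$, the inseparable degree of $F/\Fq(\alpha_i)$. By Lemma \ref{lem-degree},
\begin{equation}\label{eq-intersect}
\text{for }h\in H(\alpha_i),\qquad [h]\in X_j\iff h\in H(\alpha_j).
\end{equation}

\subsubsection{Meromorphic functions}\label{sss-mero}

Let $U\subseteq C$ be a dense affine open subset. Choose $z\in F$ with poles exactly at $C\setminus U$, and a basis $(\epsilon_b)$ of $\Oc(U)$ over $\FF_Q[z]$. The rigid analytic functions on $U_{\CC_\infty}$ form a domain, free with basis $(\epsilon_b)$ over the ring of entire functions of $z$. Let $\Mc$ be the union of the fraction fields of these domains, as $U$ varies. The inverse of the $Q$-th power map of $\CC_\infty$ induces an automorphism $\sigma$ of $\Mc$ which preserves $\Kc$ and fixes $F$. It satisfies $(\sigma f)(x)=f(\varphi x)^{1/Q}$.

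For a non-constant point $x$, the points $\varphi^{-n}x$ are distinct and $|z(\varphi^{-n}x)|\to1$ as $n\to\infty$. A non-zero analytic function has finitely many zeros in $\{|z|\leq2\}$. So for $f\in\Mc^\times$,
\begin{equation}\label{eq-ord}
\ord_x(\sigma f)=\ord_{\varphi x}(f),\qquad\text{and}\qquad \ord_{\varphi^{-n}x}(f)=0\quad\text{for }n\gg0.
\end{equation}

The affinoid $\Uc:=\{|z|\leq1\}$ consists of the points whose reduction lies in $U$. Its ring is $\bigoplus_b\epsilon_b\TT$, where $\TT$ is the Tate algebra in $z$. Its supremum norm is multiplicative, and defines the \textit{Gauss norm} on $\Mc$, with residue field $\Fb(C)$.

\begin{lem}\label{lem-constants}
The fixed field of $\sigma$ in $\Mc$ is $F$. If $\sigma f=\lambda f$ with $f\in\Mc^\times$ and $\lambda\in F^\times$, then $\lambda$ is a root of unity.
\end{lem}

\begin{proof}
For a suitable $U$, a given element of $\Mc$ lies in $\bigoplus_b\epsilon_b\Frac\TT$. The fixed field of $\sigma$ in $\Frac\TT$ is $\FF_Q(z)$ by \cite[Lemma 3.3.2]{Pap08}. This gives the first assertion. For the second, $\|f\|^{1/Q}=\|\sigma f\|=\|f\|$ gives $\|f\|=1$. The reduction $\bar f\in\Fb(C)^\times$ satisfies $\sigma\bar f=\lambda\bar f$ and is fixed by some $\sigma^e$ with $e\geq1$. Hence $\lambda^e=1$.
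\end{proof}

\subsection{From values to functions}\label{ss-values}

We use the following result with constant field $\FF_Q$.

\begin{thm}[{\cite[Proposition 3.1.3]{ABP04}, \cite[Theorem 1.2]{Cha09}}]\label{thm-abp}
Let $\Theta$ be a square matrix over $\kb[z]$ with $\det\Theta(0)\neq0$, and let $g$ be a column vector over $\TT$ with $\sigma g=\Theta g$. Then $g$ is entire. Let $z_0\in\kb\setminus\Fb$ satisfy $\det\Theta(z_0^{Q^{-n}})\neq0$ for all $n\geq1$. For every row vector $c$ over $\kb$ with $c\,g(z_0)=0$, there is a row vector $P$ over $\kb[z]$ with $Pg=0$ and $P(z_0)=c$.
\end{thm}

\begin{prop}\label{prop-values}
Put $\xi_n:=\varphi^{-n}\xi$. Let $\psi$ be a column vector over $\Mc$ with $\sigma\psi=B\psi$, where $B$ is a matrix over $\Kc$ which is regular and invertible at $\xi_n$ for all $n\geq1$. Then $\psi$ is regular at $\xi$, and
$$
\trdeg_{\kb}\kb(\psi(\xi))=\trdeg_{\Kc}\Kc(\psi).
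$$
\end{prop}

\begin{proof}
By \eqref{eq-ord} and descending induction, $\psi$ is regular at $\xi_n$ for all $n\geq0$, and
$$
\psi(\xi_{n-1})^{1/Q}=B(\xi_n)\psi(\xi_n)\qquad(n\geq1).
$$
So the dimension of the $\kb$-span of the entries of $\psi(\xi_n)$ does not depend on $n$. We claim that it equals the dimension $\mu$ of the $\Kc$-span of the entries of $\psi$. Specializing the relations over $\Kc$ at $\xi_n$, for $n\gg0$, shows that it is at most $\mu$.

Choose $U$ on which $\psi$ is meromorphic. The entries of $\psi$ and $B^{\pm1}$ have finitely many poles in $\Uc$. After removing the reductions of these poles from $U$, we may assume that they have none. Let $\tilde\psi$ be the vector over $\TT$ of the coordinates of $\psi$ in the basis $(\epsilon_b)$. Then $\sigma\tilde\psi=\tilde B\tilde\psi$, where $\tilde B$ is the matrix of $B$ as a $\kb(z)$-linear map. The entries of $\tilde B^{\pm1}$ have no poles in $|z|\leq1$.

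Let $a\in\kb[z]$ be a common denominator of $\tilde B$, with $a(0)=1$ and no zeros in $|z|\leq1$. The product $\omega:=\prod_{n\geq1}\sigma^{-n}(a)$ is a non-zero entire function with $\sigma\omega=a\omega$. So Theorem \ref{thm-abp} applies to $g:=\omega\tilde\psi$ and $\Theta:=a\tilde B$, at the point $z_n:=z(\xi_n)$, for $n\gg0$.

Let $g'_1,\dots,g'_u$ be a basis of the $\kb[z]$-module $J$ generated by the entries of $g$. Suppose that $\sum c_ig'_i(z_n)=0$ with $c_i\in\kb$. Write $\sum c_ig'_i=P_0g$ with $P_0$ over $\kb[z]$, and lift the relation $P_0(z_n)$ to $P$. Then $\sum c_ig'_i=(P_0-P)g\in(z-z_n)J$, so all $c_i$ vanish. Thus the $g'_i(z_n)$ are linearly independent over $\kb$.

Now $\omega\psi=Eg'$ for a matrix $E$ over $\Kc$, whose rank is at least $\mu$. This identity holds on $\Uc$, hence on $U_{\CC_\infty}$. For $n\gg0$, the matrix $E(\xi_n)$ has the same rank as $E$, and $\omega(z_n)\neq0$. This proves the claim.

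The vector of all monomials of degree at most $N$ in the entries of $\psi$ also satisfies the hypothesis of the proposition. By the claim, the filtered algebras $\kb[\psi(\xi)]$ and $\Kc[\psi]$ have the same Hilbert function. Hence they have the same transcendence degree.
\end{proof}

\subsubsection{The difference modules}\label{sss-modules}

Let $(\Phi_i,\Phi_{0,i},\Psi_i)$ be the data defining $\Pc_i$. Apply $f\mapsto f^{[\alpha_i]}$ to all coefficients, iterate \eqref{eq-triv} $L$ times, and substitute $t=t_i$. Keeping the same letters, we get invertible matrices $\Psi_i$ over $\Mc$ with
$$
\sigma\Psi_i=B_i\Psi_iB_{0,i}^{-1},\qquad
B_i:=\Phi_i^{(1-L)}\cdots\Phi_i^{(-1)}\Phi_i,\qquad
\kb(\Psi_i(\xi))=\Pc_i^{[\alpha_i]},
$$
where $B_{0,i}$ is formed from $\Phi_{0,i}$ in the same way. The poles of $B_{0,i}^{\pm1}$ are constant. The poles of $B_i^{\pm1}$ lie over $t_i=\infty$ and $t_i=\alpha_i^{q^{-n}}$, $0\leq n<L$. So Proposition \ref{prop-values} applies to the entries of any subset of the $\Psi_i$.

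We are free to enlarge $F$. First arrange that every $\Phi_{0,i}$ has coefficients in $\FF_Q$. Then $B_{0,i}$ is a matrix over $F$, and an extension of the constant field of degree $e$ replaces it by $B_{0,i}^e$. Adjoin all the eigenvalues, and pass to the normal closure over $\Fq(\alpha_r)$. Finally make a constant extension of sufficiently divisible degree, which kills the unipotent parts and the roots of unity. We may therefore assume:
\begin{itemize}
\item $F$ is normal over $\Fq(\alpha_r)$;
\item the $B_{0,i}$ are diagonalizable over $F$, and their eigenvalues generate a free subgroup of $F^\times$, with basis $\lambda_1,\dots,\lambda_\kappa$.
\end{itemize}

Let $\Lc:=\Mc(y_1,\dots,y_\kappa)$, with indeterminates $y_j$ and $\sigma y_j:=\lambda_jy_j$. The fixed field of $\sigma$ in $\Lc$ is still $F$. Indeed, write a fixed element as a quotient of coprime Laurent polynomials, the denominator having constant term $1$. Since $\sigma$ preserves supports, both are fixed, term by term. By Lemma \ref{lem-constants}, both lie in $F$.

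For non-constant $x$, we extend $\ord_x$ to $\Lc$ by taking the minimum over the coefficients of a polynomial in the $y_j$. Let $\Oc_x\subseteq\Lc$ be the valuation ring. The $\lambda_j$ are units at $x$, so \eqref{eq-ord} holds on $\Lc^\times$.

A \textit{$\sigma$-module} $N$ is a space of row vectors over $\Kc$ with an operator $a\mapsto\sigma(a)B$, where $B$ is invertible. We denote this operator by $\sigma$ too. We call $N$ \textit{trivial} if it has a basis of fixed vectors. A \textit{fundamental matrix} of $N$ is an invertible matrix $Y$ over $\Lc$ with $\sigma Y=BY$. Let $\langle N\rangle$ be the category generated by $N$ under direct sums, tensor products, duals and subquotients.

Let $M_i$ be the $\sigma$-module with matrix $B_i$, and $M_0$ the one with matrix $\operatorname{diag}(\lambda_1,\dots,\lambda_\kappa)$. There are invertible matrices $Y_i$ over $F[y_1^{\pm1},\dots,y_\kappa^{\pm1}]$ with $\sigma Y_i=B_{0,i}Y_i$. Then $\Psi_iY_i$ is a fundamental matrix of $M_i$. From now on, all $\sigma$-modules lie in $\langle M_0\oplus\dots\oplus M_r\rangle$.

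\subsubsection{Galois groups}

We recall the standard Tannakian theory (see \cite[\S9]{Del90} and \cite[\S\S3--4]{Pap08}). Since $\Lc$ and $\Kc$ have the same fixed field $F$, every $N$ as above has a fundamental matrix $Y$, and $N\mapsto(N\otimes\Lc)^\sigma$ is a fiber functor over $F$. Let $G(N)$ be the group of $\langle N\rangle$, and put
$$
R(N):=\Kc[Y,\det Y^{-1}]\subseteq\Lc,\qquad d(N):=\dim G(N).
$$
The ring $R(N)$ is the coordinate ring of the $G(N)_{\Kc}$-torsor comparing this fiber functor with the forgetful one. (That coordinate ring corresponds to the regular representation. It thus has no proper non-zero $\sigma$-stable ideal, and embeds in $\Lc$.) In particular $d(N)=\trdeg_{\Kc}R(N)$. By Proposition \ref{prop-values}, for $I\subseteq\{1,\dots,r\}$,
\begin{equation}\label{eq-dimension}
d\Bigl(M_0\oplus\bigoplus_{i\in I}M_i\Bigr)=\kappa+\trdeg_{\kb}\kb\bigl(\Pc_i^{[\alpha_i]}\bigm|i\in I\bigr).
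\end{equation}

\begin{lem}\label{lem-galois}
\begin{enumerate}
\item If $N'\in\langle N\rangle$, then $R(N')\subseteq R(N)$. If moreover $d(N')=d(N)$, then $R(N)$ is integral over $R(N')$.
\item If $d(N_1\oplus N_2)<d(N_1)+d(N_2)$, then $\langle N_1\rangle$ and $\langle N_2\rangle$ have a non-trivial object in common.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The homomorphism $G(N)\to G(N')$ is faithfully flat. If the dimensions agree, it is finite, and so is the corresponding map of torsors.

(2) Let $K_i$ be the kernel of $G:=G(N_1\oplus N_2)\to G(N_i)$. Then $G/K_1K_2$ has dimension at least $d(N_1)+d(N_2)-\dim G>0$. Take a faithful representation of this group.
\end{proof}

\subsection{Legs of difference modules}\label{ss-legs}

The next definition records the singularities which survive every change of basis. Such invariants are familiar for difference equations (cf. \cite{vdPS97}), and the name is taken from the theory of shtukas.

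\begin{defn}
An orbit in $\mathfrak X$ is a \textit{leg} of $N$ if some element of $R(N)$ has negative order at infinitely many of its points. Let $\Leg(N)$ be the set of legs.
\end{defn}

Equivalently, $Y\notin\GL(\Oc_x)$ for infinitely many $x$ in the orbit. By \eqref{eq-ord}, we have $Y\in\GL(\Oc_{\varphi^{-n}x})$ for $n\gg0$. Moreover, $Y\in\GL(\Oc_{\varphi^nx})$ if and only if $\sigma^{2n}Y\in\GL(\Oc_{\varphi^{-n}x})$. So the orbit of $x$ is not a leg if and only if
\begin{equation}\label{eq-leg}
\sigma^{2n-1}(B)\cdots\sigma(B)B\text{ is regular and invertible at }\varphi^{-n}x\text{ for all }n\gg0.
\end{equation}
If an orbit contains no pole of $B^{\pm1}$, then $Y\in\GL(\Oc_x)$ at all its points. In particular,
$$
\Leg(M_0)=\emptyset\qquad\text{and}\qquad\Leg(M_i)\subseteq X_i\quad(1\leq i\leq r).
$$

\begin{lem}\label{lem-legs}
We have $\Leg(N_1\oplus N_2)=\Leg(N_1)\cup\Leg(N_2)$. If $N'\in\langle N\rangle$, then $\Leg(N')\subseteq\Leg(N)$, with equality if $d(N')=d(N)$.
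\end{lem}

\begin{proof}
The first assertion follows from the description by $Y$. The others follow from Lemma \ref{lem-galois}(1), because a root of a monic polynomial over $\Oc_x$ which lies in $\Lc$ lies in $\Oc_x$.
\end{proof}

The next result is where mixedness is used. Its second step is Drinfeld's argument for shtukas without legs.

\begin{prop}\label{prop-nolegs}
If $N\in\langle M_r\rangle$ has no legs, then $N$ is trivial.
\end{prop}

\begin{proof}
\textit{Step 1: purity.} Write $t=t_r$. Call a $\sigma$-module \textit{pure of weight} $w\in\QQ$ if the following holds for every constant point $c$. There are $e\in\NN$, with $\varphi^ec=c$ and $ew\in\ZZ$, and a lattice $\Lf_c$ over the local ring of $C_{\kb}$ at $c$, such that
\begin{equation}\label{eq-pure}
\sigma^e\Lf_c=t^{ew}\Lf_c\ \text{ if }t(c)=\infty,\qquad\sigma^e\Lf_c=\Lf_c\ \text{ otherwise.}
\end{equation}
Here $e$ may be replaced by any multiple. Purity passes to subquotients, by taking intersections and images of lattices. It also passes to tensor products and duals. The matrix $B_r$ is regular and invertible at all constant points with $t(c)\neq\infty$. Since the $r$-th motive is mixed, $M_r$ therefore has a filtration with pure quotients. Hence every simple object of $\langle M_r\rangle$ is pure.

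\textit{Step 2: simple objects.} Let $N$ be simple, of weight $w$, with matrix $B$ and fundamental matrix $Y$. For non-constant $x$, put
$$
\Lf_x:=\{a\in N\mid aY\text{ has entries in }\Oc_x\}.
$$
Then $\sigma\Lf_{\varphi x}=\Lf_x$, and $\Lf_x$ is the standard lattice whenever $Y\in\GL(\Oc_x)$. So every $\Lf_x$ is a lattice. As $N$ has no legs, and only finitely many orbits contain a pole of $B^{\pm1}$, all but finitely many $\Lf_x$ are standard.

Let $S$ be a finite $\varphi$-stable set of constant points containing the poles of $t$ and the constant poles of $B^{\pm1}$. At $c\in S$ take lattices as in \eqref{eq-pure}, with a common $e$. At the other constant points take the standard lattice. These lattices are the stalks of a vector bundle $\Ec$ on $C_{\kb}$. The operator $\sigma^e$ maps $\Ec$ semilinearly onto $\Ec(ew\cdot(t)_\infty)$. Comparing degrees gives $w=0$.

Thus $\sigma^e$ acts bijectively on the finite-dimensional $\kb$-space $H^0(C_{\kb},\Ec(n(t)_\infty))$, which spans $N$ over $\Kc$ for $n\gg0$. By Lang's theorem, this space has a basis fixed by $\sigma^e$. Galois descent for the extension $\FF_{Q^e}/\FF_Q$ now shows that $N$ is spanned by vectors fixed by $\sigma$.

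\textit{Step 3: extensions.} In general, the subquotients of $N$ have no legs. By induction on the rank and Step 2, $N$ has a trivial submodule with trivial quotient of rank one. So $R(N)$ is generated over $\Kc$ by elements $f$ with $\sigma f-f\in\Kc$. It suffices to show that each such $f$ lies in $\Kc$.

As in Step 2, $f$ has negative order at only finitely many non-constant points $x$. At each of them, $\sigma^{-n}f$ is regular for $n\gg0$, and $f-\sigma^{-n}f\in\Kc$. So the polar parts of $f$ are polar parts of rational functions. By the Chinese remainder theorem on $U_{\kb}$, we may subtract an element of $\Kc$ and assume that $f$ is regular at all non-constant points. Then $\sigma f-f$ has only constant poles, so it lies in $F\otimes_{\FF_Q}\kb$. The map $\sigma-1$ is surjective on this ring, because it is surjective on $\kb$. Hence $f$ is the sum of an element of $\Kc$ and an element fixed by $\sigma$. Thus $f\in\Kc$.
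\end{proof}

\begin{prop}\label{prop-density}
If $N\in\langle M_r\rangle$ is non-trivial, then $d(M_r)\cdot\#\Leg(N)\geq\#X_r$.
\end{prop}

\begin{proof}
Let $\Gamma:=\Aut(F/\Fq(\alpha_r))$. It acts on $\mathfrak X$ by $\gamma[h]:=[h\circ\gamma^{-1}]$. As $F$ is normal over $\Fq(\alpha_r)$, the action on $X_r$ is simply transitive.

Let $\gamma\in\Gamma$ act on $\FF_Q$ as $\Fr^a$. Then $\tilde\gamma:=\gamma\otimes\Fr^a$ is an automorphism of $\Kc$ which commutes with $\sigma$ and fixes $t_r$. It carries the valuation at $x$ to the valuation at $\Fr^a\circ x\circ\gamma^{-1}$. Applying $\tilde\gamma$ to matrices gives an exact tensor autoequivalence $N\mapsto\gamma N$ of the category of all $\sigma$-modules.

The module $\gamma M_r$ has matrix $B_r^{(a)}$. The identity $B_r^{(-1)}=\sigma(\Phi_r)B_r\Phi_r^{-1}$ and its twists show that $\gamma M_r\simeq M_r$. So $\gamma N\in\langle M_r\rangle$, and $\Leg(\gamma N)=\gamma\Leg(N)$ by \eqref{eq-leg}.

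By Proposition \ref{prop-nolegs}, $\Leg(N)$ is a non-empty subset of $X_r$. Choose $\gamma_1,\dots,\gamma_u\in\Gamma$ so that the sets $\gamma_j\Leg(N)$ cover $X_r$, and none is contained in the union of the preceding ones. By Lemma \ref{lem-legs},
$$
0<d(\gamma_1N)<d(\gamma_1N\oplus\gamma_2N)<\dots<d(\gamma_1N\oplus\dots\oplus\gamma_uN)\leq d(M_r).
$$
Hence $u\leq d(M_r)$. Since $\#X_r\leq u\cdot\#\Leg(N)$, the result follows.
\end{proof}

\subsection{The independence theorem}\label{ss-proof-main}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By induction, it suffices to show that $\Pc_r^{[\alpha_r]}$ is algebraically independent of the compositum of the other fields. Choose $F$ as in \S\ref{sss-modules}.

An object common to $\langle M_0\rangle$ and $\langle M_r\rangle$ has no legs, so it is trivial by Proposition \ref{prop-nolegs}. By Lemma \ref{lem-galois}(2), $d(M_0\oplus M_r)=\kappa+d(M_r)$. Then \eqref{eq-dimension} gives $d(M_r)=n_r$.

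Put $M':=M_0\oplus\dots\oplus M_{r-1}$, and suppose that the independence fails. By \eqref{eq-dimension}, $d(M'\oplus M_r)<d(M')+d(M_r)$. So there is a non-trivial $N$ lying in both $\langle M'\rangle$ and $\langle M_r\rangle$. By Lemma \ref{lem-legs},
$$
\Leg(N)\subseteq\bigcup_{j<r}(X_r\cap X_j).
$$
Identify $X_r$ with $\Gamma$ by $[h]\mapsto h|_F$ for $h\in H(\alpha_r)$. By \eqref{eq-intersect}, $X_r\cap X_j$ is the subgroup $\Aut(F/\Fq(\alpha_r,\alpha_j))$, of index $s(\alpha_r,\alpha_j)$. Proposition \ref{prop-density} now gives
$$
1\leq n_r\cdot\frac{\#\Leg(N)}{\#X_r}\leq\sum_{j<r}\frac{n_r}{s(\alpha_r,\alpha_j)},
$$
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-finite}]
Order the points so that the separable degree of $F/\Fq(\alpha_i)$ is non-decreasing in $i$. Then $s(\alpha_j,\alpha_i)\leq s(\alpha_i,\alpha_j)$ for $j<i$. By Theorem \ref{thm-main}, there are $j<i$ with $s(\alpha_i,\alpha_j)\leq n(r-1)$. Put $E:=\Fq(\alpha_i,\alpha_j)$. Let $\alpha_i'$ and $\alpha_j'$ be the $p$-power roots of $\alpha_i$ and $\alpha_j$ which lie in $E\setminus E^p$. Then $E=\Fq(\alpha_i',\alpha_j')$ is separable over $\Fq(\alpha_i')$ and over $\Fq(\alpha_j')$, of degrees $s(\alpha_i,\alpha_j)$ and $s(\alpha_j,\alpha_i)$. These are the partial degrees of the irreducible polynomial over $\Fq$ vanishing at $(\alpha_i',\alpha_j')$.
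\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-holder}]
Let $\rho_j$ be the $j$-th iterate of $\rho$, and put $f_j:=f^{[\rho_j(\T)]}$. Substituting $\rho(\T)$ for $\T$ is an endomorphism of the field $k_\infty$ which preserves $k$ and sends $f_j$ to $f_{j+1}$. If some $f_e$ were algebraic over $k(f_0,\dots,f_{e-1})$, the same would therefore hold for all later $f_j$. So it suffices to show that the $f_j$ generate a field of infinite transcendence degree.

Let $f$ be algebraic over a period field of transcendence degree $n$, and let $s\geq2$ be the separable degree of $\rho$. Choose $e$ with $s^e>n+1$, and put $\alpha_i:=\rho_{ei}(\T)$. Then $s(\alpha_i,\alpha_j)=s^{e(i-j)}$ for $j<i$. Hence $\sum_{j<i}n/s(\alpha_i,\alpha_j)<n/(s^e-1)<1$. By Theorem \ref{thm-main}, the $f_{ei}$ are algebraically independent.
\end{proof}

\subsection{Relations among gamma values}\label{ss-gamma}

Fix $\ell\in\NN$. If $|\alpha_i|\leq1$, let $\varepsilon_i\in\Fb$ satisfy $|\alpha_i-\varepsilon_i|<1$, and let $d_i$ be its degree over $\Fq$. Choose $F$ as in \S\ref{sss-curve}, with $L$ divisible by $\ell$ and by all the $d_i$. For $n\in\ZZ$ and $j\in\ZZ/\ell\ZZ$, put
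$$
u_{i,n}:=
\begin{cases}
1-t_i/\alpha_i^{q^n}, & |\alpha_i|>1,\\
(t_i-\alpha_i^{q^n})/(t_i-\varepsilon_i^{q^n}), & |\alpha_i|\leq1,
\end{cases}
\qquad\qquad
\Omega_{i,j}:=\prod_{\substack{n\geq1\\ n\equiv j\ (\ell)}}u_{i,n}\in\Mc^\times .
$$
For a single place, these are the products used in \cite{CPTY10} and \cite{CWY24}. Since $\sigma u_{i,n}=u_{i,n-L}$, the quotient $\sigma\Omega_{i,j}/\Omega_{i,j}$ is the product of the $u_{i,n}$ with $-L<n\leq0$ and $n\equiv j\pmod\ell$. So Proposition \ref{prop-values} applies to any finite set of monomials $\Omega^\nu:=\prod\Omega_{i,j}^{\nu_{i,j}}$ with $\nu_{i,j}\in\ZZ$.

\begin{lem}\label{lem-monomial}
We have $\Omega^\nu\in\Kc$ if and only if
$$
\Delta_\nu:=\sum_{i,j}\nu_{i,j}\,e_i\,\delta_j(\alpha_i)=0.
$$
Monomials which are distinct modulo $\Kc^\times$ are linearly independent over $\Kc$.
\end{lem}

\begin{proof}
The non-constant zeros of $u_{i,n}$ are the points $\Fr^n\circ h|_F$, where $h\in H(\alpha_i)$ acts on $\FF_Q$ as $\Fr^{-n}$. Each has multiplicity $e_i$. By Lemma \ref{lem-degree}, such a point is a zero of $u_{i',n'}$ if and only if $n'=n$ and $h\in H(\alpha_{i'})$. So the order of $\Omega^\nu$ at this point is $\Delta_\nu(h)$ if $n\geq1$. If $\Delta_\nu\neq0$, then $\Omega^\nu$ has infinitely many zeros or poles, and does not lie in $\Kc$.

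Suppose that $\Delta_\nu=0$. By the same count, $b:=\sigma\Omega^\nu/\Omega^\nu\in\Kc^\times$ has only constant zeros and poles. So $b\in\kb^\times\cdot\Fb(C)^\times$. Every $u_{i,n}$ has Gauss norm $1$ and reduction $1$, hence so does $b$. Therefore $b\in\kb^\times$. Choose $c\in\kb^\times$ with $c^{1/Q}=bc$. Then $\Omega^\nu/c$ is fixed by $\sigma$, so $\Omega^\nu\in\Kc$ by Lemma \ref{lem-constants}.

Finally, take a shortest linear relation $\sum a_\nu\Omega^\nu=0$ among monomials distinct modulo $\Kc^\times$. Applying $\sigma$ gives a relation among the same monomials, which must be proportional to the first. So the ratio of any two terms is fixed by $\sigma$, and lies in $F$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gamma}]
Write $a\sim b$ if $a/b\in\kb^\times$. Put $\pi_{i,j}:=\Pi(q^j/(1-q^\ell);\alpha_i)$ for $0\leq j<\ell$, and read $j$ modulo $\ell$. The digits of $y\in(q^\ell-1)^{-1}\ZZ$ are eventually periodic with period $\ell$. So $\Pi(y;\alpha_i)$ is a monomial in the $\pi_{i,j}$, up to $\kb^\times$. The recursion for $D_n$ gives
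$$
\frac{\overline{D}_n}{\overline{D}_{n-1}^{\,q}}=1-\frac{\T}{\T^{q^n}}\quad(n\geq1),\qquad
\frac{-\tilde D_n}{(-\tilde D_{n-1})^q}=\frac{\T^{q^n}-\T}{\T^{q^{n-d}}-\T}\quad(n>d).
$$
Take the product over $n\equiv j\pmod\ell$ and substitute $\alpha_i$. Since $\varepsilon_i^{q^n}=\varepsilon_i^{q^{n-d_i}}$, we obtain
\begin{equation}\label{eq-gamma-omega}
\frac{\pi_{i,j}}{\pi_{i,j-1}^{\,q}}\sim W_{i,j}(\xi),\qquad\text{where}\quad
W_{i,j}:=
\begin{cases}
\Omega_{i,j}, & |\alpha_i|>1,\\
\Omega_{i,j}/\Omega_{i,j-d_i}, & |\alpha_i|\leq1.
\end{cases}
\end{equation}
For each $i$, the exponent matrix on the left has determinant $1-q^\ell\neq0$. So the gamma values and the $W_{i,j}(\xi)$ have the same transcendence degree, and the same multiplicative rank modulo $\kb^\times$.

Let $\mu:=\dim_\QQ\sum_iV_\ell(\alpha_i)$. By Lemma \ref{lem-monomial}, the $W_{i,j}$ have multiplicative rank $\mu$ modulo $\Kc^\times$, and transcendence degree $\mu$ over $\Kc$. By Proposition \ref{prop-values}, their values have transcendence degree $\mu$. A monomial which lies in $\Kc$ has an algebraic value at $\xi$, so the multiplicative rank of the values is also $\mu$. Every maximal multiplicatively independent set of these gamma values is therefore a transcendence basis.
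\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-mobius}]
(1) By Theorem \ref{thm-gamma}, the two fields are dependent if and only if $V_\ell(\alpha)\cap V_\ell(\beta)\neq0$ for some $\ell$. The functions $\delta_j$ with different $j$ have disjoint supports, so this forces $\delta_j(\alpha)=\delta_j(\beta)$ for some $j$. The support of $\delta_j(\alpha)$ is a left coset of $\Aut(\kb/\FF_{q^\ell}(\alpha))$. Hence $\FF_{q^\ell}(\alpha)$ and $\FF_{q^\ell}(\beta)$ have the same perfect closure. This means that $\beta^{p^a}\in\PGL_2(\FF_{q^\ell})\cdot\alpha$ for some $a\in\ZZ$.

Conversely, let $\beta^{p^a}\in\PGL_2(\FF_{q^e})\cdot\alpha$, where we may assume that $e$ is divisible by the degrees of $v(\alpha)$ and $v(\beta)$. Take $\ell=2e$. Then $\delta_0(\alpha)-\delta_e(\alpha)=\delta_0(\beta)-\delta_e(\beta)$ is a non-zero element of $V_\ell(\alpha)\cap V_\ell(\beta)$.

(2) By Theorem \ref{thm-gamma}, the condition on $\beta$ says that $V_\ell(\beta)\subseteq V_\ell(\T)$ for all $\ell$ divisible by a suitable integer, after raising the level on the right if necessary. Raising the level does not matter. Indeed, a function in $\bigcup_{\ell'}V_{\ell'}(\T)$ is supported on $H(\T)$, and for $\ell>\deg v$ the supports of the $\eta_j(\beta)$ cover $H(\beta)$. So the condition implies $H(\beta)\subseteq H(\T)$, that is, $\T^{p^b}\in\Fq(\beta)$ for some $b\geq0$. By (1), this rational function of $\beta$ has separable degree one. Thus $\beta^{p^a}\in\PGL_2(\Fq)\cdot\T$ for some $a$. The reduction of $\beta$ then lies in $\Fq$, and $\deg v=1$. Conversely, if $v=\T-\varepsilon$, take $\beta=\varepsilon+1/\T$. Then $H(\beta)=H(\T)$, so $V_\ell(\beta)\subseteq V_\ell(\T)$ for all $\ell$.
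\end{proof}

\subsection{Independence of multiple zeta values}\label{ss-mzv}

\begin{proof}[Proof of Theorem \ref{thm-mzv}]
Take $\ell=1$ in \S\ref{ss-gamma}, so that $\delta_0(\alpha_i)=\one_{H(\alpha_i)}$. By Carlitz's formula, $\zeta_A(q-1)$ is a $k^\times$-multiple of the $(q-1)$-st power of the Carlitz period. Hence $\zeta_A(q-1)^{[\alpha_i]}\sim\Omega_{i,0}(\xi)^{1-q}$. If the functions $\one_{H(\alpha_i)}$ are linearly dependent, Lemma \ref{lem-monomial} gives a monomial relation among these transcendental numbers.

Suppose now that the functions are linearly independent. By Anderson-Thakur \cite{AT09}, $\zeta_A(s_1,\dots,s_e)$ lies in the $\infty$-adic period field of a $t$-motive whose matrix is lower triangular with diagonal
$$
(t-\T)^{s_1+\dots+s_e},\quad(t-\T)^{s_2+\dots+s_e},\quad\dots,\quad(t-\T)^{s_e},\quad1.
$$
Take a finite direct sum of such motives, and form $M_1,\dots,M_r$ as in \S\ref{sss-modules}. Here $M_0=0$. Let $T_i$ be the rank one $\sigma$-module with matrix $\prod_{0\leq n<L}(t_i-\alpha_i^{q^{-n}})$. Then $M_i$ has a finite descending filtration, indexed by $w\in\ZZ$, whose $w$-th quotient is a direct sum of copies of $T_i^{\otimes w}$. This property passes to direct sums, tensor products, duals and subquotients. So it holds for every object of $\langle M_i\rangle$.

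By induction on $r$, \eqref{eq-dimension} and Lemma \ref{lem-galois}(2), it suffices to exclude a non-trivial $N$ lying in both $\langle M_r\rangle$ and $\langle M_1\oplus\dots\oplus M_{r-1}\rangle$. Such an $N$ has a subquotient $T_r^{\otimes w}$ with $w\neq0$. Every simple object of the second category is a tensor product of powers of $T_1,\dots,T_{r-1}$. So some $\bigotimes_iT_i^{\otimes w_i}$ with $w_r\neq0$ is trivial. Its matrix then has the form $\sigma(a)/a$ with $a\in\Kc^\times$, and the orders of such a function add up to zero on every orbit in $\mathfrak X$. This says that $\sum_iw_ie_i\one_{X_i}=0$. By \eqref{eq-intersect}, we get $\sum_iw_ie_i\one_{H(\alpha_i)}=0$, a contradiction.

It remains to prove the last assertion. Suppose that there is a non-trivial linear relation among the $\one_{H(\alpha_i)}$. Let $\alpha$ be a polynomial of maximal degree $d$ occurring in it. As $p\nmid d$, we can write $\alpha=cu^d$ with $c\in\Fq^\times$ and $u\in\T+\Fq[[1/\T]]$. Let $\varepsilon$ be a primitive $d$-th root of unity. The continuous $\Fb$-automorphism $u\mapsto\varepsilon u$ of $\Fb((1/\T))$ fixes $\alpha$. It thus sends $\T$ to an algebraic element $\T'\in\varepsilon\T+\Fb[[1/\T]]$. Choose $h\in H$ with $h(\T)=\T'$. Then $h\in H(\alpha)$.

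Comparing leading terms, we see that the degree of every non-zero polynomial in $A$ fixed by $h$ is divisible by $d$. So if $h$ fixes another polynomial $\alpha'$ occurring in the relation, then $\deg\alpha'=d$, and $\alpha-c'\alpha'$ is constant for a suitable $c'\in\Fq^\times$. This contradicts $\Fq[\alpha]\neq\Fq[\alpha']$. Evaluating the relation at $h$ now shows that the coefficient of $\one_{H(\alpha)}$ is zero, which is absurd.
\end{proof}

\end{document}
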